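\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\def\R{\mathbb R}
\def\N{\mathbb N}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\PP{\mathbb P}
\def\E{\mathbf E}
\def\F{\mathbf F}
\def\C{\mathbf C}
\def\B{\mathcal B}
\def\G{\mathcal G}
\def\M{\mathcal M}
\def\U{\mathcal U}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mass}{mass}

\begin{document}

\title[Self-similar subsets of self-similar sets]{Self-similar subsets of self-similar sets\\ without line segments}
\author{Claude}
\date{Autonomous unpublished manuscript}

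\begin{abstract}
Feng, Rao and Wang proved that the contraction ratios of a non-trivial self-similar subset of the middle-third Cantor set are powers of $3$. We find the corresponding restriction for every self-similar set $\E\subset\R^d$ with the weak separation condition. Either $\E$ contains a line segment, or each contraction ratio of each non-trivial self-similar subset of $\E$ is a product of non-negative rational powers of the ratios of $\E$. The same holds for affine images of self-similar sets. In particular, the affine embedding conjecture of Feng, Huang and Rao is true in every dimension when the ambient set satisfies the open set condition.
\end{abstract}

\maketitle

\section{Introduction}\label{S-1}

Let $\E\subset\R^d$ be a self-similar set. Which contraction ratios can a self-similar subset of $\E$ have? For the middle-third Cantor set $\C$ this is part of a question of Mattila, and Feng, Rao and Wang \cite[Theorem 1.1]{FRW} showed that only integer powers of $3$ occur. We study the question for general $\E$.

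By an \emph{iterated function system} (IFS) we mean a finite family $\Psi=\{\psi_j\}_{j=1}^\ell$ of contracting similitudes of a Euclidean space. It \emph{generates} the unique non-empty compact set $\E=\bigcup_j\psi_j(\E)$, which is \emph{non-trivial} if it has more than one point. Ratios are always taken positive. If $r_j$ is the ratio of $\psi_j$, put
\[
\Gamma(\Psi)=\{r_1^{t_1}\cdots r_\ell^{t_\ell}:\ t_j\in\Q,\ t_j\geq0\}.
\]
Feng, Huang and Rao proposed the following.

\begin{conj}[{\cite[Conjecture 1.2]{FHR}}]\label{conj}
Let $\E,\F\subset\R^d$ be non-trivial totally disconnected sets, generated by $\Psi$ and $\Phi$. If an invertible affine map sends $\F$ into $\E$, then every ratio of $\Phi$ lies in $\Gamma(\Psi)$.
\end{conj}

For a word $w=j_1\ldots j_n$ write $\psi_w=\psi_{j_1}\circ\cdots\circ\psi_{j_n}$ and $r_w=r_{j_1}\cdots r_{j_n}$. The empty word gives the identity and the ratio $1$. For $\delta>0$, let $\Psi_\delta$ be the set of maps $\psi_w$ such that $r_w\leq\delta$ and no proper prefix of $w$ has this property. We say that $\Psi$ satisfies the \emph{weak separation condition} (WSC; cf.\ \cite{LN,Zer}) if there is $N\in\N$ such that
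\begin{equation}\label{e-wsc}
\#\{\psi\in\Psi_\delta:\ \psi(\E)\cap B(y,\delta)\neq\emptyset\}\leq N
\quad\text{for all } y\in\R^d,\ \delta>0.
\end{equation}
Balls are closed, and we count maps rather than words, so exact overlaps are allowed. The open set condition (OSC) implies the WSC by the usual volume argument.

Our main result reads as follows.

\begin{thm}\label{thm-main}
Let $\E\subset\R^d$ be generated by an IFS $\Psi$ satisfying the WSC, and suppose that $\E$ contains no line segment. Let $\F\subset\R^m$ be generated by an arbitrary IFS $\Phi$. If an affine map $f:\R^m\to\R^d$ is non-constant on $\F$ and $f(\F)\subseteq\E$, then every ratio of $\Phi$ lies in $\Gamma(\Psi)$.
\end{thm}

Thus Conjecture \ref{conj} holds whenever $\Psi$ satisfies the WSC. There is no condition on the dimension of $\E$, on the arithmetic of the ratios or on the orthogonal parts, and total disconnectedness is relaxed to the absence of segments. Within the WSC class, both this hypothesis and the conclusion are sharp.

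\begin{cor}\label{cor-1}
Let $\E$ be non-trivial and generated by an IFS $\Psi$ satisfying the WSC. Let $\mathcal R$ be the set of $\rho\in(0,1)$ such that $\rho^q$, for some $q\in\N$, is a ratio of an IFS generating a non-trivial subset of $\E$. If $\E$ contains a line segment, then $\mathcal R=(0,1)$. Otherwise $\mathcal R=\Gamma(\Psi)\cap(0,1)$.
\end{cor}

\begin{ex}
Let $\E$ be generated by $\{x/3,(x+3)/4\}$. No non-trivial self-similar subset of $\E$ has a ratio $(4/9)^n$, although $4/9=(1/3)^2(1/4)^{-1}$. As a connected example, the von Koch curve satisfies the OSC and contains no segment. So the ratios of its non-trivial self-similar subsets are rational powers of $3$.
\end{ex}

We record two more consequences. The first assumes no separation, and the second concerns intersections.

\begin{cor}\label{cor-2}
Conjecture \ref{conj} holds whenever the Assouad dimension of $\E$ is less than $1$.
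\end{cor}

\begin{cor}\label{cor-3}
Let $\E,\F\subset\R^d$ be non-trivial and generated by $\Psi$ and $\Phi$, both satisfying the OSC. Suppose that $\E$ contains no line segment and that some ratio of $\Phi$ is not in $\Gamma(\Psi)$. Then $\dim_H(\E\cap f(\F))<\dim_H\F$ for every $C^1$ diffeomorphism $f$ of $\R^d$.
\end{cor}

Several cases of Conjecture \ref{conj} were known. Feng, Huang and Rao \cite{FHR} treated strongly separated $\Psi$ with equal ratios and $\dim_H\E<1/2$, as well as some systems of Pisot type. On the line, the case of equal ratios follows from the work of Shmerkin \cite{Shm} (under the OSC) and Wu \cite{Wu} (under strong separation) on Furstenberg's intersection conjecture. For unequal ratios, Feng and Xiong \cite{FX} proved the conjecture for strongly separated $\E$ of small dimension, with a threshold of at most $1/4$. Algom \cite{Alg1,Alg2} obtained results when $\dim_H\E-\dim_H\F$ is small.

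The closest work is that of Algom, Hochman and Wu \cite{AHW}. They consider strongly separated subsets of the line and the weaker conclusion in which the exponents $t_j$ may be negative. They prove it when all ratios are algebraic, for almost every choice of ratios, and in some further cases. There is also a very recent preprint of Shmerkin and Usuki \cite{SU} on non-homogeneous slicing. We have not been able to compare its statements with ours, and it may overlap with the case $d=1$ of Theorem \ref{thm-main}. Nothing from it is used here.

We do not prove Conjecture \ref{conj} for arbitrary overlapping systems. Section \ref{S-7} shows that this would settle a case of a question of Peres and Solomyak.

As in \cite{FHR,FX,AHW}, the proof renormalizes one embedding to produce many, whose logarithmic scales form a multi-rotation orbit. Such orbits can be thin \cite{Kat,Hoc}, which has been the main obstacle. We get around it in three steps.
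\begin{enumerate}
\item We replace the embedded set by a sum of as many linear images of it as will fit in $\E$. The number of summands is bounded because $\E$ contains no segment.
\item Two embeddings that nearly agree at a point and have different linear parts tend to create one more summand. By maximality such pairs are rare. This gives an entropy bound for the set of scales, and the bound is stable under sums.
\item If the theorem fails, the necklace splitting theorem shows that a bounded number of sums and differences of scales fill an interval. This contradicts the entropy bound.
\end{enumerate}
The idea in (2) of magnifying nearby embeddings at the scale of their distance comes from \cite{AHW}. Step (3) is modelled on \cite[Theorem 1.5(i)]{FX}, which treats two rotations. The blow-up and Baire category arguments follow \cite[Section 2]{FHR}, and the reduction to equal ratios adapts the one in \cite{FRW}.

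Step (1) occupies Section \ref{S-2}, step (2) Sections \ref{S-3} and \ref{S-4}, and step (3) Section \ref{S-5}. The results above are proved in Section \ref{S-6}, and Section \ref{S-7} contains remarks. The necklace theorem and the entropy inequalities that we use are stated in Appendix \ref{S-A}.

\section{Maximal sums}\label{S-2}

Most of the paper is devoted to the following special case.

\begin{thm}\label{thm-hom}
Let $\E$ and $\Psi$ be as in Theorem \ref{thm-main}. Let $X\subset\R^m$ be generated by an IFS whose maps all have the same ratio $\alpha$. If some affine map is non-constant on $X$ and sends $X$ into $\E$, then $\alpha^q=r_w$ for some $q\in\N$ and some word $w$.
\end{thm}

We keep these hypotheses until the theorem is proved in Section \ref{S-6}. The affine hull of $X$ is invariant under its IFS, so we may assume that it is $\R^m$. We may also assume that $0\in X$, $\diam X\leq1$ and $\diam\E\leq1$. Put $r_*=\min_jr_j$. For $0<\delta<1/r_*$, the maps in $\Psi_\delta$ have ratios in $(r_*\delta,\delta]$, and their images of $\E$ cover $\E$.

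For $R>0$, the WSC gives a bound $N(R)$ for the number of $\psi\in\Psi_\delta$ with $\psi(\E)$ meeting a given ball of radius $R\delta$. Let $\U_R$ be the family of unions of $N(R)$ sets $h(\E)$, where $h$ is a similitude with ratio in $[r_*,1]$ and $h(\E)$ meets $B(0,R)$. This family is compact in the Hausdorff metric. For all $y\in\R^d$ and $0<\delta\leq1$,
\begin{equation}\label{e-U}
\delta^{-1}(\E-y)\cap B(0,R)\ \text{ is contained in a member of }\U_R.
\end{equation}
A \emph{piece} of a self-similar set is its image under a composition of maps of its IFS. By Baire's theorem, if a self-similar set is covered by finitely many closed sets, then one of them contains a piece.

\begin{lem}\label{lem-cube}
For each $c\in(0,1]$ there is $k_0$ such that $\E$ contains no set
$b+\{0,e_1\}+\dots+\{0,e_k\}$ with $k\geq k_0$, $0<\delta\leq1/k$ and $c\delta\leq|e_i|\leq\delta$ for all $i$.
\end{lem}

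\begin{proof}
Suppose that $\E$ contains such sets with $k$ arbitrarily large. For each of them, there is a coordinate in which the absolute values of the entries of the $e_i$ add up to at least $ck\delta/d$. Changing $b$ and the signs of the $e_i$, we may assume that these entries are non-negative. Then $v=(k\delta)^{-1}\sum_ie_i$ satisfies $c/d\leq|v|\leq1$.

Given $\lambda\in[0,1]$, keep each $e_i$ independently with probability $\lambda$. The sum of the retained vectors has mean $\lambda\sum_i e_i$ and variance at most $k\delta^2$. Hence $(k\delta)^{-1}(\E-b)\cap B(0,1)$ has a point within $k^{-1/2}$ of $\lambda v$. By \eqref{e-U} and compactness, some member of $\U_1$ contains a segment. By Baire's theorem a similar copy of $\E$ contains a segment, a contradiction.
\end{proof}

For $k\in\N$, the set $X^k$ is generated by the products of $k$ maps from the IFS of $X$. These are similitudes of ratio $\alpha$ with orthogonal parts in $O(m)^k$. Let $\mu_k$ be the self-similar measure on $X^k$ with equal weights. It has support $X^k$ and is the $k$-fold product of $\mu_1$.

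Call an affine map $(x_1,\dots,x_k)\mapsto b+\sum_iM_ix_i$ from $(\R^m)^k$ to $\R^d$ \emph{full} if every $M_i$ is non-zero. Call $k$ \emph{admissible} if some full map sends $X^k$ into $\E$. By hypothesis, $1$ is admissible.

\begin{lem}\label{lem-max}
There is a largest admissible integer.
\end{lem}

\begin{proof}
Since $X$ affinely spans $\R^m$, there is $c'\in(0,1]$ with $c'\|M\|\leq\diam MX\leq\|M\|$ for all linear $M:\R^m\to\R^d$. Let $b+\sum_{i=1}^kM_iX\subseteq\E$ with all $M_i\neq0$, and take $0<\delta\leq\min\{1/k,\|M_1\|,\dots,\|M_k\|\}$. Replacing $X$ in each summand by a suitable piece, we may assume that $\alpha\delta<\|M_i\|\leq\delta$ for all $i$. Now Lemma \ref{lem-cube}, with $c=c'\alpha$, bounds $k$.
\end{proof}

From now on $k$ is the largest admissible integer. Write $Z=X^k$ and $\mu=\mu_k$, and let $\{\varphi_a\}_{a\in\Sigma}$ be the product IFS of $Z$. Rescaling $X$, we assume that $\diam Z\leq1$; recall that $0\in Z$. Fix a full map $f_*$ with $f_*(Z)\subseteq\E$. Passing to a piece of $Z$, we assume that its linear part $M_*$ has norm at most $r_*/2$. Put
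\[
\M=\{cPM_*O:\ 1\leq c\leq1/r_*,\ P\in O(d),\ O\in O(m)^k\}.
\]
This is a compact set of full linear maps of norm at most $1/2$.

The maximality of $k$ is used only through the next lemma.

\begin{lem}\label{lem-non}
For every $\epsilon>0$ there is $\eta\in(0,1)$ with the following property. If $M\in\M$, $L:\R^{mk}\to\R^d$ is linear with $\alpha r_*\leq\|L\|\leq1/r_*$, $b\in\R^d$ and $0<\delta\leq1$, then
\[
(\mu\times\mu)\{(x,y):\ \dist(b+\delta(Mx+Ly),\E)\leq\eta\delta\}\leq\epsilon.
\]
\end{lem}

\begin{proof}
We first show that if $M$ is full and $L\neq0$, then for every $b$,
\begin{equation}\label{e-zero}
(\mu\times\mu)\{(x,y):\ b+Mx+Ly\in\E\}=0.
\end{equation}
Suppose not. One of the $k$ blocks of $L$ is non-zero. Fixing the other components of $y$ by Fubini's theorem, we obtain a full map $g$ on $(\R^m)^{k+1}$ with $\mu_{k+1}(g^{-1}\E)>0$. By martingale convergence in the coding space, there are compositions $\phi_n$ of $n$ maps from the IFS of $X^{k+1}$ such that $\mu_{k+1}((g\phi_n)^{-1}\E)\to1$.

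The maps $g_n=\alpha^{-n}(g\phi_n-g\phi_n(0))$ are obtained by composing the linear part of $g$ with elements of $O(m)^{k+1}$. By \eqref{e-U}, there are $R$ and $U_n\in\U_R$ with $\mu_{k+1}(g_n^{-1}U_n)\to1$. Along a subsequence, $g_n$ tends to a full map $g_\infty$ and $U_n$ tends to some $U\in\U_R$. Then $g_\infty(x)\in U$ for almost every $x$, and hence for all $x\in X^{k+1}$. By Baire's theorem, $g_\infty$ sends a piece of $X^{k+1}$ into a similar copy of $\E$. So $k+1$ is admissible, a contradiction. This proves \eqref{e-zero}.

Now suppose that the lemma fails for some $\epsilon$. Put $R=2+1/r_*$. By \eqref{e-U}, there are $M_n$, $L_n$ as in the statement and $U_n\in\U_R$ such that
\[
(\mu\times\mu)\{(x,y):\ \dist(M_nx+L_ny,U_n)\leq1/n\}>\epsilon .
\]
Pass to a subsequence along which $M_n\to M$, $L_n\to L$ and $U_n\to U$. The points lying in infinitely many of these sets have measure at least $\epsilon$, and they satisfy $Mx+Ly\in U$. Hence $Mx+Ly\in h(\E)$ on a set of positive measure, for some similitude $h$. Applying $h^{-1}$ contradicts \eqref{e-zero}.
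\end{proof}

\section{Renormalizations and crossings}\label{S-3}

Let $\G$ be the set of affine maps $g:\R^{mk}\to\R^d$ whose linear part $M$ lies in $\M$ and satisfies $\|M\|<\|M_*\|/r_*$. For such $g$ put
\[
\theta(g)=\log\frac{\|M\|}{\|M_*\|}\in[0,\log(1/r_*)),\qquad \mass(g)=\mu(g^{-1}\E).
\]
We call $\theta(g)$ the \emph{scale} of $g$. For $\kappa>0$ let
\[
\G_\kappa=\{g\in\G:\ \mass(g)\geq\kappa\},\qquad A_\kappa=\theta(\G_\kappa).
\]

Let $g\in\G$, $u\in\Sigma^t$ and $\delta=e^{\theta(g)}\alpha^t$. For $\psi_w\in\Psi_\delta$, the map $\psi_w^{-1}g\varphi_u$ is called a \emph{$u$-renormalization} of $g$. It belongs to $\G$, and
\begin{equation}\label{e-theta}
\theta(\psi_w^{-1}g\varphi_u)=\theta(g)+t\log\alpha-\log r_w .
\end{equation}
The set $g\varphi_u(Z)$ has diameter at most $\delta$. So by \eqref{e-wsc}, at most $N$ of the $u$-renormalizations of $g$ send some point of $Z$ into $\E$.

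\begin{de}\label{de-cross}
Let $j\geq0$ and $\kappa>0$. A map $x\mapsto Mx+b$ in $\G$ is \emph{$(j,\kappa)$-crossed} if there is a map $x\mapsto M'x+b'$ in $\G_\kappa$ with
\[
\alpha^{j+1}<\|M'-M\|\leq\alpha^j,\qquad |b'-b|\leq4\alpha^j/r_* .
\]
A word $u$ is a \emph{$(j,\kappa)$-crossing} for $g\in\G$ if some $u$-renormalization of $g$ is $(j,\kappa)$-crossed.
\end{de}

Let $\PP$ be the uniform Bernoulli measure on $\Sigma^\N$ and $\pi:\Sigma^\N\to Z$ the coding map. Write $\xi|t$ for the first $t$ letters of $\xi$. The next proposition says that crossings are rare. The reason is that a crossing forces the appearance of $\E$, seen $j$ levels further down, to carry information about the letters following $u$. The total amount of such information is bounded.

\begin{pro}\label{pro-cross}
For every $\kappa>0$ there is $K=K(\kappa)$ such that for all $g\in\G$ and $n\geq0$,
\[
\sum_{t=0}^n\PP\{\xi:\ \xi|t\text{ is an $(n-t,\kappa)$-crossing for }g\}\leq K.
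\]
\end{pro}

\begin{proof}
Let $\eta$ be given by Lemma \ref{lem-non} for $\epsilon=\kappa/2$, and choose $p\in\N$ with $\alpha^p/r_*\leq\eta/3$. Put $R=5/r_*^2$. For $z\in\Sigma^n$ define a function on $Z\times B(0,R)$ by
\[
D_z(x,\zeta)=\min\{1,\ \alpha^{-n}\dist(g\varphi_z(x)+\alpha^n\zeta,\E)\}.
\]
It is $1$-Lipschitz in each variable. By the Arzel\`a--Ascoli theorem, $\Sigma^n$ can be split into at most $Q$ classes such that $\|D_z-D_{z'}\|_\infty\leq\eta/3$ within each class. Here $Q$ does not depend on $g$ or $n$. Choose a representative of each class. Let $\chi$ be the representative of the class of $\xi|n$, regarded as a random variable.

Let $t\leq n-p$, and suppose that $u\in\Sigma^t$ is an $(n-t,\kappa)$-crossing for $g$. Let $\psi^{-1}g\varphi_u$ be the crossed renormalization and $g'\in\G_\kappa$ the map given by Definition \ref{de-cross}. The ratio of $\psi$ lies between $r_*\alpha^t$ and $\alpha^t/r_*$. Hence
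\[
\psi g'(y)=g\varphi_u(y)+\alpha^n(Ly+e),\qquad \alpha r_*\leq\|L\|\leq1/r_*,\quad|e|\leq4/r_*^2,
\]
for some linear map $L$ and vector $e$. Since $\psi(\E)\subseteq\E$, this point lies in $\E$ for all $y$ in a set of $\mu$-measure at least $\kappa$. For $z\in\Sigma^n$ and $v\in\Sigma^p$ put
\[
G(z,v)=\mu\{x:\ D_z(x,L\varphi_v(0)+e)\leq2\eta/3\}.
\]

Condition on $\xi|t=u$, and let $\mathbf v=\xi_{t+1}\ldots\xi_{t+p}$. Let $x$ have law $\mu$ and be independent of $\xi$. Then $y=\varphi_{\xi_{t+1}\ldots\xi_n}(x)$ has law $\mu$. So with probability at least $\kappa$ we have $D_{\xi|n}(x,Ly+e)=0$. Since $|Ly-L\varphi_{\mathbf v}(0)|\leq\eta/3$, this event implies $D_\chi(x,L\varphi_{\mathbf v}(0)+e)\leq2\eta/3$. Therefore
\begin{equation}\label{e-joint}
\mathbb E\big(G(\chi,\mathbf v)\ \big|\ \xi|t=u\big)\geq\kappa .
\end{equation}

On the other hand, fix $z\in\Sigma^n$. The linear part of $g\varphi_z$ lies in $\alpha^n\M$, so Lemma \ref{lem-non} with $\delta=\alpha^n$ gives
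\begin{equation}\label{e-prod}
|\Sigma|^{-p}\sum_{v\in\Sigma^p}G(z,v)\leq(\mu\times\mu)\{(x,y):\ D_z(x,Ly+e)\leq\eta\}\leq\kappa/2 .
\end{equation}
Thus the mean of $G$ is at least $\kappa$ under the conditional joint law of $(\chi,\mathbf v)$, and at most $\kappa/2$ under the product of its marginals. By Pinsker's inequality \eqref{e-pinsker}, the mutual information of $\chi$ and $\mathbf v$ given $\xi|t=u$ is at least $\kappa^2/2$.

Put $\mathsf h_t=H(\chi\mid\xi_1,\dots,\xi_t)\in[0,\log Q]$. Averaging over $u$, we get
\[
\frac{\kappa^2}{2}\,\PP\{\xi|t\text{ is an $(n-t,\kappa)$-crossing for }g\}\leq\mathsf h_t-\mathsf h_{t+p}.
\]
The sum of the right-hand side over $0\leq t\leq n-p$ telescopes and is at most $p\log Q$. There are at most $p$ other values of $t$. So we may take $K=p+2\kappa^{-2}p\log Q$.
\end{proof}

\section{An entropy bound for the scales}\label{S-4}

For a bounded real random variable $\vartheta$ and $s\in\N$, let $H_s(\vartheta)$ be the entropy of $\lfloor\alpha^{-s}\vartheta\rfloor$. Let $\B$ be the finite set of words $w$ over $\{1,\dots,\ell\}$ with $r_w>\alpha r_*$, including the empty word. Put $C_0=2\log(|\Sigma||\B|)$.

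\begin{pro}\label{pro-ent}
For every $\kappa>0$ and $q\in\N$,
\[
\limsup_{n\to\infty}\ \sup_\vartheta\ \sum_{i=0}^{q-1}\frac{H_{2^in}(\vartheta)}{2^in}\leq C_0,
\]
where $\vartheta$ ranges over the random variables taking finitely many values, all in $A_\kappa$.
\end{pro}

The point is that $C_0$ does not depend on $q$. We shall build a process over a fixed finite alphabet in which a typical block of length $s$ nearly determines $\vartheta$ to precision $\alpha^s$. Adjacent blocks then share information, so the entropy per letter drops each time the block length is doubled.

\subsection{The process}
Fix $\kappa$, $q$ and $\vartheta$. For each value of $\vartheta$ choose a map in $\G_\kappa$ with that scale. This defines a random map $g$ with $\theta(g)=\vartheta$. Given $\vartheta$, choose $\xi\in\Sigma^\N$ according to $\PP$ conditioned on $g(\pi\xi)\in\E$. Write $\Pr$ for the resulting probability. Then
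\begin{equation}\label{e-dom}
\text{the conditional law of $\xi$ given $\vartheta$ is at most }\kappa^{-1}\PP .
\end{equation}

Take the lexicographically first $\Psi$-coding of the point $g(\pi\xi)$. Let $W_t$ be its shortest prefix with $r_{W_t}\leq e^{\vartheta}\alpha^t$, and put
\[
g_t=\psi_{W_t}^{-1}\,g\,\varphi_{\xi|t}.
\]
This is a $(\xi|t)$-renormalization of $g$. The word $W_0$ is empty, and $W_{t+1}=W_tw_t$ for some word $w_t$. By \eqref{e-theta},
\begin{equation}\label{e-r}
r_{w_t\ldots w_{t+s-1}}=\alpha^se^{\theta(g_t)-\theta(g_{t+s})}\in(\alpha^sr_*,\ \alpha^s/r_*).
\end{equation}
In particular $w_t\in\B$. If $\sigma$ denotes the shift, then for all $t,s\geq0$,
\begin{equation}\label{e-point}
g_t(\pi\sigma^t\xi)\in\psi_{w_t\ldots w_{t+s-1}}(\E).
\end{equation}
Define
\[
Y_t=(\xi_{t+1},w_t)\in\Sigma\times\B,\qquad Y_t^s=(Y_t,\dots,Y_{t+s-1}).
\]

In the rest of this section $T=(2^qn)^2$, $s\in\{n,2n,\dots,2^qn\}$ and $V_s=\lfloor\alpha^{-s}\vartheta\rfloor$. Asymptotic notation refers to $n\to\infty$ with $\kappa$ and $q$ fixed, and is uniform in $\vartheta$.

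\begin{lem}\label{lem-block}
We have $\displaystyle\frac1T\sum_{t=0}^{T-1}H(V_s\mid Y_t^s)=o(s)$.
\end{lem}

\begin{proof}
Fix $\kappa'>0$. Let $J_t$ be the set of $j\in\{0,\dots,s-1\}$ such that $g_t$ is $(j,\kappa')$-crossed, and consider the event
\[
\Omega_t=\{g_t\in\G_{\kappa'}\ \text{ and }\ |J_t|\leq\sqrt s\}.
\]

\emph{Step 1: $\Omega_t$ is likely for most $t$.} Fix the value of $\vartheta$ and a word $u\in\Sigma^t$. If $\xi|t=u$, then $g_t$ is one of at most $N$ maps. For each such map $g'$, the event $\{\xi|t=u,\ g_t=g'\}$ implies $g'(\pi\sigma^t\xi)\in\E$. By \eqref{e-dom}, its conditional probability is at most $\kappa^{-1}|\Sigma|^{-t}\mass(g')$. Hence
\[
\Pr(g_t\notin\G_{\kappa'})\leq N\kappa'/\kappa .
\]
If $j\in J_t$, then $\xi|t$ is a $(j,\kappa')$-crossing for $g$. Group the pairs $(t,j)$ according to $t+j$, and apply \eqref{e-dom} and Proposition \ref{pro-cross}. This gives
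\[
\sum_{t<T}\mathbb E|J_t|\leq(T+s)K(\kappa')/\kappa .
\]
By Markov's inequality,
\begin{equation}\label{e-bad}
\frac1T\sum_{t<T}\Pr(\Omega_t^c)\leq\frac{N\kappa'}{\kappa}+\frac{2K(\kappa')}{\kappa\sqrt s}.
\end{equation}

\emph{Step 2: on $\Omega_t$, the block $Y_t^s$ leaves few possibilities for $V_s$.} Fix $t<T$, a value of $Y_t^s$, and a set $J$ with $|J|\leq\sqrt s$. Let $S$ be the set of values of $g_t$ on the event that $\Omega_t$ holds, $Y_t^s$ has the given value, and $J_t=J$. The value of $Y_t^s$ specifies the words $v=\xi_{t+1}\ldots\xi_{t+s}$ and $w=w_t\ldots w_{t+s-1}$. By \eqref{e-point}, each map in $S$ sends some point of $\varphi_v(Z)$ into $\psi_w(\E)$.

Let $Mx+b$ and $M'x+b'$ be two maps in $S$, and put $y=\varphi_v(0)$. By \eqref{e-r},
\[
|(M'-M)y+b'-b|\leq2\alpha^s+r_w\leq3\alpha^s/r_* .
\]
Suppose that $\alpha^{j+1}<\|M'-M\|\leq\alpha^j$ with $0\leq j<s$. Since $|y|\leq1$, we get $|b'-b|\leq4\alpha^j/r_*$. Both maps lie in $\G_{\kappa'}$, so they are $(j,\kappa')$-crossed, and therefore $j\in J$.

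Let $n_j$ be the largest number of linear parts of maps in $S$ with pairwise distances greater than $\alpha^j$. Then $n_0\leq1$, and we have just shown that $n_{j+1}=n_j$ for $j<s$ outside $J$. In every case $n_{j+1}\leq C_1n_j$, where $C_1\geq1$ depends only on $\alpha$ and $dmk$. So the linear parts of the maps in $S$ are covered by at most $C_1^{\sqrt s}$ balls of radius $\alpha^s$. As $\log\|M\|$ is Lipschitz on $\M$, the set $\theta(S)$ is covered by that many intervals of length $O(\alpha^s)$.

By \eqref{e-theta}, $\vartheta=\theta(g_t)-t\log\alpha+\log r_{W_t}$. The number $r_{W_t}$ is a product of $t$ factors from $\{r_w:w\in\B\}$, so it takes at most $T^{|\B|}$ values. There are at most $(s+1)^{\sqrt s}$ choices of $J$. Hence, on $\Omega_t$ and for a given value of $Y_t^s$, the number of possible values of $V_s$ is
\[
O\big(T^{|\B|}(C_1(s+1))^{\sqrt s}\big)=e^{o(s)}.
\]

\emph{Step 3.} Altogether $V_s$ takes $O(\alpha^{-s})$ values. Conditioning also on whether $\Omega_t$ occurs, we obtain
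\[
H(V_s\mid Y_t^s)\leq o(s)+\Pr(\Omega_t^c)\,s\log(1/\alpha),
\]
uniformly in $t<T$. By \eqref{e-bad}, the average in the lemma is at most
\[
N\kappa'\kappa^{-1}s\log(1/\alpha)+o(s).
\]
Since $\kappa'$ was arbitrary, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{pro-ent}}
Put $h(s)=T^{-1}\sum_{t<T}H(Y_t^s)$, so that $0\leq h(s)\leq sC_0/2$. By \eqref{e-common},
\[
H(Y_t^{2s})\leq H(Y_t^s)+H(Y_{t+s}^s)-H(V_s)+H(V_s\mid Y_t^s)+H(V_s\mid Y_{t+s}^s).
\]
Average over $0\leq t<T$. Each term is $O(s)$, so shifting the range of $t$ by $s$ changes its average by $O(s^2/T)=O(1)$. Lemma \ref{lem-block} therefore gives $h(2s)\leq2h(s)-H_s(\vartheta)+o(s)$, that is,
\[
\frac{H_s(\vartheta)}{s}\leq2\left(\frac{h(s)}{s}-\frac{h(2s)}{2s}\right)+o(1).
\]
Summing over $s=n,2n,\dots,2^{q-1}n$ gives the bound $C_0+o(1)$. \qed

\section{Sums of scales}\label{S-5}

For $w\in\B$ put $\gamma_w=\log\alpha-\log r_w$. An \emph{orbit of length $L$} is a sequence $a_0,\dots,a_L$ of real numbers with $a_{t+1}-a_t\in\{\gamma_w:w\in\B\}$ for all $t<L$.

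Cylinders of $\E$ may touch or overlap, so renormalization can lose mass. The first lemma shows that the loss can be controlled. Its proof is a variant of the argument for Brown's lemma on piecewise syndetic sets \cite{Bro}.

\begin{lem}\label{lem-chain}
There is $\kappa>0$ such that $A_\kappa$ contains arbitrarily long orbits.
\end{lem}

\begin{proof}
Fix $a\in\Sigma$. For $t\geq0$, let \emph{level $t$} consist of the $a^t$-renormalizations of $f_*$ with positive mass. Each level has at most $N$ elements. Since $f_*(Z)\subseteq\E$, their masses add up to at least $1$.

Let $g=\psi_W^{-1}f_*\varphi_{a^{t+1}}$ be in level $t+1$, where $W$ is a word defining a map of $\Psi_{\alpha^{t+1}}$. Write $W=W'w$, where $W'$ is the shortest prefix with $r_{W'}\leq\alpha^t$. Put $g'=\psi_{W'}^{-1}f_*\varphi_{a^t}$, so that $g=\psi_w^{-1}g'\varphi_a$. By \eqref{e-theta}, $w\in\B$ and $\theta(g)-\theta(g')=\gamma_w$. Also $g(x)\in\E$ implies $g'\varphi_a(x)\in\E$, so
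\begin{equation}\label{e-parent}
\mass(g')\geq\mass(g)/|\Sigma| .
\end{equation}
Thus $g'$ is in level $t$. For each $g$ fix one such $g'$ and call it the parent of $g$. A \emph{chain} is a sequence of elements of consecutive levels, each the parent of the next. It suffices to find $\kappa>0$ for which there are arbitrarily long chains in $\G_\kappa$.

Suppose that there is no such $\kappa$. We prove by induction on $i$ that there are $\kappa_i>0$ and an integer $c_i\geq0$ with this property: for every $t\geq0$, one of the levels $t,\dots,t+c_i$ has at least $i$ elements of mass at least $\kappa_i$. For $i=N+1$ this is absurd. For $i=1$ take $\kappa_1=1/N$ and $c_1=0$.

Assume the statement for $i$. By our supposition, there is $L$ such that every chain of $L+1$ elements has an element of mass less than $\kappa_i|\Sigma|^{-c_i}$. Put $c_{i+1}=L+c_i$. Given $t$, take an element of level $t+c_{i+1}$ with mass at least $1/N$. Consider the chain $(g_s)_{t\leq s\leq t+c_{i+1}}$ ending at it. By \eqref{e-parent}, all its elements have mass at least $|\Sigma|^{-c_{i+1}}/N$.

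For some $s\leq t+L$ we have $\mass(g_s)<\kappa_i|\Sigma|^{-c_i}$. By \eqref{e-parent} again, $\mass(g_{s'})<\kappa_i$ for $s\leq s'\leq s+c_i$. One of these levels $s'$ has $i$ elements of mass at least $\kappa_i$, and $g_{s'}$ is not among them. This proves the statement for $i+1$, with $\kappa_{i+1}=\min\{\kappa_i,|\Sigma|^{-c_{i+1}}/N\}$.
\end{proof}

\begin{lem}\label{lem-neck}
Suppose that $\sum_{w\in\B}z_w\gamma_w\neq0$ whenever the $z_w$ are non-negative integers, not all zero. Let $A\subset\R$ be bounded and contain arbitrarily long orbits. Put $D=|\B|$ and
\[
S=\underbrace{(A-A)+\dots+(A-A)}_{D}.
\]
Then there is a finite set $S_0$ such that the closure of $S+S_0$ contains a non-degenerate interval.
\end{lem}

\begin{proof}
Write $\gamma=(\gamma_w)\in\R^\B$. For each $L$ take an orbit $a_0,\dots,a_L$ in $A$. Colour $[t,t+1)$ with a word $w\in\B$ such that $a_{t+1}-a_t=\gamma_w$. Let $p^{(L)}\in\R^\B$ be the vector of the proportions of the colours in $[0,L)$. Along a subsequence, $p^{(L)}$ tends to a probability vector $p$. Since $|\langle\gamma,p^{(L)}\rangle|\leq\diam(A)/L$, we have $\langle\gamma,p\rangle=0$.

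Fix $\lambda>0$, and apply Theorem \ref{thm-alon} to this colouring with $q=\lceil L/\lambda\rceil$. There are at most $(q-1)D+1\leq qD$ intervals, so some family consists of at most $D$ of them. The amounts of the colours in this family form the vector $(L/q)p^{(L)}$, which tends to $\lambda p$ along the subsequence. Round the endpoints of these intervals down to integers. For large $L$, the new amounts form a vector $z\in\Z^\B$ with
\[
|z-\lambda p|_\infty\leq2D+1.
\]
An interval $[s,t)$ with integer endpoints contributes $a_t-a_s$ to $\langle\gamma,z\rangle$. Since $0\in A-A$, it follows that $\langle\gamma,z\rangle\in S$.

Put $S_0=\{\langle\gamma,e\rangle:e\in\Z^\B,\ |e|_\infty\leq2D+2\}$. We have shown that
\begin{equation}\label{e-near}
\langle\gamma,z\rangle\in S+S_0\quad\text{if } z\in\Z^\B\text{ and }|z-\lambda p|_\infty\leq1\text{ for some }\lambda>0 .
\end{equation}

Let $V$ be the smallest subspace of $\R^\B$ that contains $p$ and is spanned by rational vectors. By Kronecker's theorem, $\{\lambda p:\lambda>0\}$ is dense in $V/(V\cap\Z^\B)$. So each $v\in V$ with $|v|_\infty<1$ is a limit of vectors $z_n-\lambda_np$, with $z_n\in\Z^\B$ and $\lambda_n>0$. Then $\langle\gamma,z_n\rangle\to\langle\gamma,v\rangle$. By \eqref{e-near}, $\langle\gamma,v\rangle$ lies in the closure of $S+S_0$.

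It remains to check that $\gamma$ is not orthogonal to $V$. By minimality, every vector of $V$ vanishes in the coordinates where $p$ does. So a rational vector of $V$ sufficiently close to $p$ is non-zero and has non-negative entries. By hypothesis it is not orthogonal to $\gamma$.
\end{proof}

\section{The proofs of Theorem \ref{thm-main} and its corollaries}\label{S-6}

\begin{proof}[Proof of Theorem \ref{thm-hom}]
Suppose that $\sum_wz_w\gamma_w=0$ for some non-negative integers $z_w$, not all zero. Then $\alpha^{\sum_w z_w}=\prod_wr_w^{z_w}$, which is the desired relation. We assume that there are no such integers and derive a contradiction.

Take $\kappa$ from Lemma \ref{lem-chain}, and apply Lemma \ref{lem-neck} to $A=A_\kappa$. Let $\tau$ be uniformly distributed on a bounded non-degenerate interval in the closure of $S+S_0$. Fix $q\in\N$. For each $n$ there is a random variable $\tau'$ with finitely many values, all in $S+S_0$, such that $|\tau-\tau'|\leq\alpha^{2^qn}$. For $s\leq2^qn$,
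\[
H_s(\tau')\geq H_s(\tau)-\log3\geq s\log(1/\alpha)-O(1).
\]

Choosing a representation of each value of $\tau'$, we can write
\[
\tau'=e+\sum_{i=1}^D(\vartheta_{2i-1}-\vartheta_{2i}),
\]
where $e$ takes values in $S_0$ and each $\vartheta_i$ takes finitely many values in $A_\kappa$. The variables $e$ and $\lfloor\alpha^{-s}\vartheta_i\rfloor$ determine $\lfloor\alpha^{-s}\tau'\rfloor$ up to a bounded number of possibilities. Hence
\[
s\log(1/\alpha)\leq\sum_{i=1}^{2D}H_s(\vartheta_i)+O(1),
\]
with a constant independent of $n$ and $s$. Divide by $s$, sum over $s=n,2n,\dots,2^{q-1}n$, and let $n\to\infty$. Proposition \ref{pro-ent} gives $q\log(1/\alpha)\leq2DC_0$. This is false for large $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $\Phi=\{\phi_i\}$ have ratios $\rho_i$, and fix $i$. Since $f$ is non-constant on $\F$, there are non-empty words $u,v$ such that $f\phi_u(\F)$ and $f\phi_v(\F)$ are disjoint. For $n\geq0$, the two maps $\phi_u\phi_v\phi_i^n$ and $\phi_v\phi_u\phi_i^n$ have the same ratio $\rho_u\rho_v\rho_i^n$. The set that they generate lies in $\F$ and meets both $\phi_u(\F)$ and $\phi_v(\F)$. So $f$ is non-constant on it, and Theorem \ref{thm-hom} gives
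\begin{equation}\label{e-cone}
\log(\rho_u\rho_v)+n\log\rho_i\in\log\Gamma(\Psi)\qquad(n\geq0).
\end{equation}

In particular, $\log(\rho_u\rho_v)$ and $\log\rho_i$ lie in the $\Q$-span of $\log r_1,\dots,\log r_\ell$. In this finite-dimensional space, $\log\Gamma(\Psi)$ is a finitely generated cone over $\Q$. Suppose that it does not contain $\log\rho_i$. By Farkas' lemma, some $\Q$-linear functional is non-negative on the cone and negative at $\log\rho_i$. This contradicts \eqref{e-cone} for large $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-1}]
If $\E$ contains a segment, then the two homotheties of ratio $\rho$ centred at its endpoints generate a non-trivial subset of $\E$, for every $\rho\in(0,1)$. Otherwise Theorem \ref{thm-main} gives $\mathcal R\subseteq\Gamma(\Psi)$. Conversely, if $\rho\in\Gamma(\Psi)\cap(0,1)$, then $\rho^q=r_w$ for some $q\in\N$ and some non-empty word $w$. The IFS $\Psi\cup\{\psi_w\}$ generates $\E$, so $\rho\in\mathcal R$.
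\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-2}]
Clearly $\E$ contains no segment. Restrict $\Psi$ to the affine hull of $\E$. Fraser, Henderson, Olson and Robinson \cite{FHOR} proved the following. If a self-similar set lies in no hyperplane, and the identity is a limit of maps $\psi_u^{-1}\psi_v\neq\mathrm{id}$, then its Assouad dimension is at least $1$. So in our case the identity is not such a limit.

This implies \eqref{e-wsc}. Indeed, for $\delta\leq1$ and $\psi$ counted in \eqref{e-wsc}, the maps $\delta^{-1}(\psi-y)$ lie in a fixed compact set of similitudes. If their number were unbounded, there would be distinct $\psi,\psi'$ with $\psi^{-1}\psi'$ arbitrarily close to the identity. Now apply Theorem \ref{thm-main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-3}]
By Theorem \ref{thm-main}, no invertible affine map sends $\F$ into $\E$. According to \cite[Theorem 1.1]{FHR}, this implies the stated inequality whenever $\Psi$ satisfies the OSC and $\dim_H\F$ equals the similarity dimension of $\Phi$. The last condition follows from the OSC for $\Phi$.
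\end{proof}

\section{Further remarks}\label{S-7}

\begin{rem}
For $\E=\C$, Theorem \ref{thm-main} says that the ratios are rational powers of $3$. Feng, Rao and Wang \cite{FRW} pass from rational to integer exponents by the Salem--Zygmund theorem on sets of uniqueness. That step has no analogue for general $\E$. If $\beta>0$ solves $\sqrt\beta=\beta+\beta^2$, then the central Cantor set with ratio $\beta$ contains a similar copy of the one with ratio $\beta^{5/2}$ \cite[Lemma 4.1]{FHR}.
\end{rem}

What remains of Conjecture \ref{conj} is the case in which $\Psi$ fails the WSC. We have neither a proof nor a counterexample there. The following elementary observation, proved by a standard chaining argument, shows that a difficulty of a different kind appears.

\begin{pro}\label{pro-sob}
Let $\E\subset\R$ be compact. Suppose that a non-zero $\omega\in L^2(\R)$ vanishes outside $\E$ and satisfies $\|\omega(\cdot+h)-\omega\|_2\leq C|h|^s$ for some $C,s>0$ and all $h$. If $0<\rho<2^{-1/(2s)}$, then $\E$ contains a similar copy of the set generated by $\{\rho x,\rho x+1\}$.
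\end{pro}

\begin{proof}
For $\lambda>0$ let $P_n=\{\lambda\sum_{i=0}^{n-1}\epsilon_i\rho^i:\epsilon_i\in\{0,1\}\}$, and put
\[
G(b)=\sum_{n\geq0}\Big(\sum_{x\in P_n}|\omega(b+x+\lambda\rho^n)-\omega(b+x)|^2\Big)^{1/2}.
\]
Then $\|G\|_2\leq C\lambda^s\sum_n2^{n/2}\rho^{ns}$, which is less than $\|\omega\|_2$ for small $\lambda$. So there is $b$ with $G(b)<|\omega(b)|$. For every $x\in\bigcup_nP_n$ we have $|\omega(b+x)-\omega(b)|\leq G(b)$. Hence $\omega(b+x)\neq0$ and $b+x\in\E$. Taking the closure completes the proof.
\end{proof}

The set $\Gamma(\Psi)$ is countable, whereas Proposition \ref{pro-sob} allows a whole interval of ratios. So Conjecture \ref{conj}, with no separation assumed, would imply that every self-similar subset of $\R$ carrying such a function $\omega$ has non-empty interior. This is a special case of the question of Peres and Solomyak \cite{PS} whether a self-similar subset of the line with positive Lebesgue measure must have interior points. As far as we know, even this case is open.

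\appendix

\section{Known results}\label{S-A}

In Section \ref{S-5} we used Alon's necklace splitting theorem.

\begin{thm}[\cite{Alon}]\label{thm-alon}
Let a bounded interval be coloured measurably with at most $D$ colours, and let $q\in\N$. The interval can be cut at no more than $(q-1)D$ points, and the resulting intervals divided into $q$ families, so that each family contains exactly $1/q$ of the measure of each colour.
\end{thm}

Entropies are taken with natural logarithms. Let $V,Y,Y'$ be random variables with finitely many values. Let $\widetilde Y'$ have the law of $Y'$ and be independent of $Y$. Pinsker's inequality (see \cite{CT}) implies that for every function $G$ with values in $[0,1]$,
\begin{equation}\label{e-pinsker}
H(Y)-H(Y\mid Y')\geq2\big(\mathbb E\,G(Y,Y')-\mathbb E\,G(Y,\widetilde Y')\big)^2 .
\end{equation}
We also used the inequality
\begin{equation}\label{e-common}
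H(Y,Y')\leq H(Y)+H(Y')-H(V)+H(V\mid Y)+H(V\mid Y').
\end{equation}
To see it, start from $H(Y,Y')\leq H(V)+H(Y\mid V)+H(Y'\mid V)$. Then substitute $H(Y\mid V)=H(Y)+H(V\mid Y)-H(V)$ and the same identity for $Y'$.

\begin{thebibliography}{99}

\bibitem{Alg1} A. Algom, Affine embeddings of Cantor sets on the line, arXiv:1607.02849.

\bibitem{Alg2} A. Algom, Affine embeddings of Cantor sets in the plane, arXiv:1709.03906.

\bibitem{AHW} A. Algom, M. Hochman and M. Wu, New results on embeddings of self-similar sets via renormalization, \emph{Proc. Lond. Math. Soc.} (3) \textbf{133} (2026), e70177; arXiv:2410.19648.

\bibitem{Alon} N. Alon, Splitting necklaces, \emph{Adv. Math.} \textbf{63} (1987), 247--253.

\bibitem{Bro} T. C. Brown, An interesting combinatorial method in the theory of locally finite semigroups, \emph{Pacific J. Math.} \textbf{36} (1971), 285--289.

\bibitem{CT} T. M. Cover and J. A. Thomas, \emph{Elements of Information Theory}, 2nd ed., Wiley, 2006.

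\bibitem{FHR} D.-J. Feng, W. Huang and H. Rao, Affine embeddings and intersections of Cantor sets, \emph{J. Math. Pures Appl.} \textbf{102} (2014), 1062--1079.

\bibitem{FRW} D.-J. Feng, H. Rao and Y. Wang, Self-similar subsets of the Cantor set, \emph{Adv. Math.} \textbf{281} (2015), 857--885.

\bibitem{FX} D.-J. Feng and Y. Xiong, Affine embeddings of Cantor sets and dimension of $\alpha\beta$-sets, \emph{Israel J. Math.} \textbf{226} (2018), 805--826.

\bibitem{FHOR} J. M. Fraser, A. M. Henderson, E. J. Olson and J. C. Robinson, On the Assouad dimension of self-similar sets with overlaps, \emph{Adv. Math.} \textbf{273} (2015), 188--214.

\bibitem{Hoc} M. Hochman, On the dimension of $\alpha\beta$-sets, arXiv:2410.19640.

\bibitem{Kat} Y. Katznelson, On $\alpha\beta$-sets, \emph{Israel J. Math.} \textbf{33} (1979), 1--4.

\bibitem{LN} K.-S. Lau and S.-M. Ngai, Multifractal measures and a weak separation condition, \emph{Adv. Math.} \textbf{141} (1999), 45--96.

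\bibitem{PS} Y. Peres and B. Solomyak, Problems on self-similar sets and self-affine sets: an update, in \emph{Fractal Geometry and Stochastics II}, Progr. Probab. \textbf{46}, Birkh\"auser, 2000, 95--106.

\bibitem{Shm} P. Shmerkin, On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions, \emph{Ann. of Math.} (2) \textbf{189} (2019), 319--391.

\bibitem{SU} P. Shmerkin and S. Usuki, Markov-driven self-similar measures and non-homogeneous slicing, arXiv:2611.00962.

\bibitem{Wu} M. Wu, A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets, \emph{Ann. of Math.} (2) \textbf{189} (2019), 707--751.

\bibitem{Zer} M. P. W. Zerner, Weak separation properties for self-similar sets, \emph{Proc. Amer. Math. Soc.} \textbf{124} (1996), 3529--3539.

\end{thebibliography}

\end{document}
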